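# The geometric Satake equivalence for split real groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split real reductive group. We identify the spherical perverse sheaves on the real affine Grassmannian of $G$ with the representations of an explicit quantum group. We also prove that the equivariant derived category is the derived category of this abelian category. In simply laced type the quantum group consists of two small quantum groups at $q=\sqrt{-1}$ sharing one Frobenius part, and the whole representation category of Lusztig's quantum group for $G^\vee$ occurs as a direct summand.

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbf R$. Put $\mathcal O=\mathbf R[[t]]$, $\mathcal K=\mathbf R((t))$ and $\mathrm{Gr}=G(\mathcal K)/G(\mathcal O)$. Let $D_G$ be the bounded $G(\mathcal O)$-equivariant constructible derived category of $\mathrm{Gr}$, with complex coefficients and supports on finitely many orbits. Its perverse heart $\mathrm{Sat}_G$ is the real Satake category. We determine both categories.

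### 1.1 Previous results

- Nadler [Nad] constructed the weight functor and identified a semisimple tensor subcategory of $\mathrm{Sat}_G$.
- Chen and Nadler [CN] identified the real Satake category with a category of sheaves on the loop space of the associated symmetric variety. They described the subcategory generated by the unit under Hecke functors in terms of an Ext algebra, and asked for a description of the whole category. They suggested that the heart consists of representations of a quantum supergroup at a root of unity.
- Explicit descriptions are known for $GL_n(\mathbf H)$ [CMNO], for Lorentzian and octonionic groups [CO], and for $U(p,q)$ [CDMN].
- For $PGL_2(\mathbf R)$, Macerato and Taylor [MT] constructed the projective objects. Following a suggestion of Dhillon and Wang, they identified one block, as an abelian category, with the principal block of quantum $SL_2$ at $q=\sqrt{-1}$. Plans to study other groups are mentioned in [CY].

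To my knowledge, neither $\mathrm{Sat}_G$ nor $D_G$ has been determined for any simple split group of rank at least two. The corresponding symmetric varieties, such as $SL_n/SO_n$, have roots of type $N$, which the conjectures of [BZSV] exclude.

### 1.2 The quantum group

Fix a split maximal torus $T$ in a Borel subgroup with unipotent radical $N$. Write $\Lambda=X_*(T)$ and $X=X^*(T)$. Let $\alpha_i,\alpha_i^\vee$ ($i\in I$) be the simple roots and coroots, and put $Q^+=\sum\mathbf Z_{\ge0}\alpha_i^\vee$. The character group of $\pi_0T(\mathbf R)$ is $X/2X$. Put
$$\Gamma=\Lambda\oplus X/2X,\qquad \beta_i^+=(\alpha_i^\vee,0),\qquad \beta_i^-=(\alpha_i^\vee,\alpha_i).$$
Define functions $h_i:\Gamma\to\mathbf Z$ and $n_i^\pm:\Gamma\to\{0,1\}$ of $(\lambda,\chi)$ by
$$h_i=\langle\alpha_i,\lambda\rangle,\qquad n_i^+\equiv\langle\chi,\alpha_i^\vee\rangle,\qquad n_i^-\equiv n_i^++h_i\pmod 2 .$$
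Choose $p:\Lambda\to\{\pm1\}$ with $p(\lambda+\alpha_i^\vee)=-p(\lambda)$ for all $i$. Put $P_i=p\,(-1)^{n_i^+}$ and $K_i^\pm=P_i(-1)^{n_i^\pm}$. Functions on $\Gamma$ act diagonally on $\Gamma$-graded spaces.

**Definition.** A *$U_G$-module* is a $\Gamma$-graded vector space with *raising* operators $E_i^\pm,e_i$ of weights $\beta_i^\pm,(2\alpha_i^\vee,0)$, and *lowering* operators $F_i^\pm,f_i$ of the opposite weights. For each $i$, omitted from the notation, and all $a,a'\in\{+,-\}$, we require:

- **(R1)** $E^aE^{a'}=-E^{a'}E^a$, $\ F^aF^{a'}=-F^{a'}F^a$, $\ [e,E^a]=[f,F^a]=0$.
- **(R2)** $[E^a,F^{a'}]=\delta_{aa'}n^aP$, $\ [e,F^a]=(1-n^a)E^aP$, $\ [f,E^a]=(1-n^a)F^aP$.
- **(R3)** $[e,f]=\frac12(h+n^++n^-)-\sum_a n^aE^aF^aP$.

We also require:

- **(R4)** For $i\ne j$, each of $E_i^\pm,e_i$ commutes with each of $F_j^\pm,f_j$.

Let $\operatorname{Rep}U_G$ be the category of finite-dimensional modules. A change of $p$ only rescales the $F_i^\pm$. No Serre relations are imposed.

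Call $G$ *standard* if its centre is connected and its derived group is simply connected. An example is $GL_n$, and every root system occurs. For standard $G$, fix $\rho\in X$ with all $\langle\rho,\alpha_i^\vee\rangle=1$, and take $p=(-1)^\rho$. The operators then act on tensor products by
$$\begin{aligned}\hat E^a&=E^a\otimes1+K^a\otimes E^a,& \hat e&=e\otimes1+1\otimes e-\textstyle\sum_aE^aK^a\otimes E^a,\\ \hat F^a&=F^a\otimes P+1\otimes F^a,& \hat f&=f\otimes1+1\otimes f-\textstyle\sum_aF^a\otimes F^aP.\end{aligned}\tag{1}$$

### 1.3 New results

**Theorem A.** *For every split $G$, the weight functor lifts to an equivalence $\mathrm{Sat}_G\simeq\operatorname{Rep}U_G$. For standard $G$ it is monoidal, taking convolution to the tensor product (1).*

**Theorem B.** *For every split $G$, the realization functor $D^b(\mathrm{Sat}_G)\to D_G$ is an equivalence. Hence $D_G\simeq D^b(\operatorname{Rep}U_G)$.*

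The analogue of Theorem B for complex groups is false.

Let $\operatorname{Rep}_q(G^\vee)$ be the category of finite-dimensional weight modules over Lusztig's quantum group at $q=\sqrt{-1}$. Write $L(\nu)$ for its simple objects. Call $\nu\in\Lambda$ *restricted* if all $\langle\alpha_i,\nu\rangle\in\{0,1\}$. For standard $G$, choose $\rho^\vee\in\Lambda$ with all $\langle\alpha_i,\rho^\vee\rangle=1$, and put $\mathrm{St}=L(\rho^\vee)$.

**Theorem C.** *Let $G$ be standard and simply laced. There is an exact faithful monoidal functor*
$$\operatorname{Res}:\operatorname{Rep}_q(G^\vee\times G^\vee)\to\mathrm{Sat}_G$$
*with the following properties.*

1. *Every object is a subquotient of a sum of objects $\operatorname{Res}(V)$ twisted by characters of $\pi_0G(\mathbf R)$.*
2. *Up to such twists, the simple objects are the $\operatorname{Res}(L(\nu)\boxtimes L(\nu'))$ with $\nu'$ restricted. Their $\Lambda$-characters are $\operatorname{ch}L(\nu)\operatorname{ch}L(\nu')$.*
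3. *$\mathrm{Sat}_G$ has enough projectives, and $V\mapsto\operatorname{Res}(V\boxtimes\mathrm{St})$ identifies $\operatorname{Rep}_q(G^\vee)$ with a direct summand of $\mathrm{Sat}_G$.*

For $GL_2$, the principal block in part 3 gives the block equivalence of [MT].

When $G(\mathbf R)$ is connected, [CN, Theorem 1.1] gives a t-exact equivalence between the real Satake category and the relative Satake category of $G_{\mathbf C}/K_{\mathbf C}$, where $K\subset G(\mathbf R)$ is maximal compact. This yields the following.

**Corollary D.** *Suppose $G(\mathbf R)$ is connected, as it is for simply connected semisimple $G$. The $G(\mathbf C[[t]])$-equivariant complexes on the loop space of $G_{\mathbf C}/K_{\mathbf C}$ that are bounded with finite-length perverse cohomology form the category $D^b(\operatorname{Rep}U_G)$.*

We do not treat braidings or non-split forms.

Several ideas are borrowed. Real fusion is used as in [MT], and reduction to rank one as in [MV]. Proposition 5.1 is modelled on the crystals of [BG]. Proposition 5.2 is a geometric form of Lusztig's description of the modified quantum group [Lus, Ch. 23]. Lemma 6.1 follows the principle that integrability forces the Serre relations [KMPY].

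**Until Section 9, $G$ is standard.**

## 2. Algebraic preliminaries

Let $\mathcal N^+$ and $\mathcal N^-$ be the free algebras on the raising and lowering generators. Give $E_i^\pm,F_i^\pm$ height 1 and $e_i,f_i$ height 2. By (R2)–(R4), the submodule generated by a graded subspace $S$ of a module is $\mathcal N^-\mathcal N^+S=\mathcal N^+\mathcal N^-S$.

The bicharacter
$$b\big((\lambda,\chi),(\lambda',\chi')\big)=(-1)^{\langle\rho,\lambda\rangle\langle\rho,\lambda'\rangle+\langle\chi,\lambda'\rangle}$$
satisfies $K_i^a=b(\beta_i^a,\cdot)$ and $P_i=b(\cdot,\beta_i^a)$. For a raising generator $x$ and a lowering generator $y$, put $K_x=b(\operatorname{wt}x,\cdot)$ and $P_y=b(\cdot,\operatorname{wt}y)$.

**Lemma 2.1.**

(a) *Let $x,y$ be raising and lowering generators with different indices $i,j$. Suppose the relations (R4) of smaller total height hold on two graded spaces with operators. Then on their tensor product*
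$$[\hat x,\hat y]=[x,y]\otimes P_y+K_x\otimes[x,y].$$

(b) *Tensor products of modules are modules, and $\operatorname{Rep}U_G$ is rigid monoidal.*

*Proof.* (a) The operators $x\otimes1$ and $1\otimes y$ commute. So do $K_x\otimes x$ and $y\otimes P_y$. The quadratic terms in (1) are $(E\otimes1)(K\otimes E)$ and $(1\otimes F)(F\otimes P)$. By hypothesis they contribute nothing to the commutator.

(b) Coassociativity is immediate, and (a) gives (R4). Fix $i$ and put $Y^a=F^aP$. Use subscripts $1,2$ for the two factors, with the convention $E_2=P\otimes E$ and $Y_2=P\otimes Y$. Thus operators $E,Y$ in different factors anticommute, as do those with different superscripts. Omit $a$, and put $s_1=(-1)^{n_1}$. Then
$$\hat n=n_1+s_1n_2,\quad \hat E=E_1+s_1E_2,\quad \hat Y=Y_1+Y_2,$$
$$\hat e=e_1+e_2-\textstyle\sum_a s_1E_1E_2,\qquad \hat f=f_1+f_2-\sum_a Y_1Y_2.$$
Relation (R1) is now clear. We have $[E_1E_2,Y_1]=-n_1E_2$ and $[E_1E_2,Y_2]=n_2E_1$, and likewise with $E,Y$ exchanged. Therefore
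$$\hat E\hat Y+\hat Y\hat E=\hat n,\qquad [\hat f,\hat E]=(1-\hat n)\hat Y,$$
$$[\hat e,\hat Y]=(1-\hat n)E_1+(1-n_1-n_2)E_2=(1-\hat n)\hat E.$$
Also $[E_1E_2,Y_1Y_2]=n_1n_2-n_2E_1Y_1-n_1E_2Y_2$, which gives
$$[\hat e,\hat f]=\tfrac12(h_1+h_2)+\textstyle\sum_a\hat n\big(\tfrac12-(E_1+s_1E_2)(Y_1+Y_2)\big).$$
These are (R2) and (R3).

So the generators, the $h_i$ and the sign characters of $\Gamma$ generate a bialgebra. By (1) it is pointed, with invertible group-like elements. It therefore has a bijective antipode, which gives rigidity. ∎

## 3. Geometric preliminaries

**Weights.** Place perverse local systems on the orbit $\mathrm{Gr}^\lambda$ in degree $\langle\rho,w_0\lambda\rangle$. This differs from $-\frac12\dim\mathrm{Gr}^\lambda$ by a constant on each component. It gives the usual heart without half-integer shifts.

Put $S_\mu=N(\mathcal K)t^\mu$ and
$$\omega_\mu(A)=R\Gamma_c(S_\mu,A)[\langle\rho,\mu\rangle],\qquad\omega=\textstyle\bigoplus_\mu\omega_\mu .$$
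The action of $\pi_0T(\mathbf R)$ refines this to a $\Gamma$-grading.

The functor $\omega$ is t-exact [Nad, §8.5], [MT, §2.3]. This follows from the bound $\dim S_\mu\cap\mathrm{Gr}^\lambda\le\langle\rho,\mu-w_0\lambda\rangle$ and hyperbolic localization. An object supported on $\overline{\mathrm{Gr}^\lambda}$ has weights between $w_0\lambda$ and $\lambda$. If $\mathrm{Gr}^\lambda$ is open in the support of $A$, then $\omega_\lambda A$ and $\omega_{w_0\lambda}A$ are shifts of the stalk there. So $\omega$ is conservative and detects the t-structure.

The stabilizer of $t^\lambda$ has component group $\pi_0T(\mathbf R)/\langle\alpha_i^\vee(-1):\langle\alpha_i,\lambda\rangle=0\rangle$. Labelled by their top weights, the irreducible equivariant local systems on orbits thus correspond to the monoid
$$\Gamma^+=\{\gamma:\ h_i(\gamma)\ge0\text{ for all }i,\ \text{ and } n_i^\pm(\gamma)=0\text{ when }h_i(\gamma)=0\}.$$
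They have rank one. Write $\tilde\Delta_\gamma\in D^{\le0}$ and $\tilde\nabla_\gamma\in D^{\ge0}$ for their $!$- and $*$-extensions. Write $\Delta_\gamma,\nabla_\gamma$ for the zeroth perverse cohomology of these, and $\mathrm{IC}_\gamma$ for the simple socle of $\nabla_\gamma$.

Let $G_i$ be the Levi subgroup with simple root $\alpha_i$. It is the product of $GL_2$ and a split torus, and we use the same $\rho$ for it. The constant term functor $\mathrm{CT}_i:D_G\to D_{G_i}$ is $*$-pullback to the Grassmannian of the parabolic, followed by $!$-pushforward. Base change gives $\omega\circ\mathrm{CT}_i=\omega$. Hence $\mathrm{CT}_i$ is t-exact.

**Fusion.** Let $\Sigma_r=\{x_1\le\dots\le x_r\}\subset\mathbf R^r$. For a space over $\Sigma_r$, let $j$ be the inclusion of the part over the interior. Call a complex $\mathcal F$ *saturated* if $\mathcal F\to j_*j^*\mathcal F$ is an isomorphism.

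Pushing forward the global twisted product gives a complex $A_1\circledast\dots\circledast A_r$ on the real Beilinson–Drinfeld Grassmannian over $\Sigma_r$ [MV, §5], [MT, §3.3]. It is the convolution over the main diagonal and the external product over the interior. It is saturated, because the twisted product is locally an external product with the constant sheaf on $\Sigma_r$, and the convolution map is proper.

Apply $\mathrm{CT}_i$ in this family. Stratify the convolution space by the parabolic semi-infinite orbits containing the intermediate modifications. By base change, the result is an iterated extension of complexes $B_1\circledast\dots\circledast B_r$, where $B_k$ is the restriction of $\mathrm{CT}_iA_k$ to one component. It is therefore saturated. So the Künneth isomorphism over the interior extends uniquely to
$$\mathrm{CT}_i(A_1\circledast\dots\circledast A_r)\cong\mathrm{CT}_iA_1\circledast\dots\circledast\mathrm{CT}_iA_r .$$
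The same argument applies to $\omega$, giving constant complexes on $\Sigma_r$.

These isomorphisms commute with $T(\mathbf R)$, which surjects onto $\pi_0G_i(\mathcal O)$. On perverse objects they are therefore equivariant. The case $r=2$ makes $\omega$ and $\mathrm{CT}_i:\mathrm{Sat}_G\to\mathrm{Sat}_{G_i}$ monoidal. Uniqueness of extensions gives associativity (take $r=3$), and shows that $\omega\circ\mathrm{CT}_i=\omega$ monoidally. In particular, convolution is t-exact.

**Duality.** View objects as $G(\mathcal K)$-equivariant kernels on $\mathrm{Gr}\times\mathrm{Gr}$. Their supports are proper over both factors. As usual for Hecke categories, the identity $\mathcal Hom(p_1^*A,p_2^!B)=\mathbb DA\boxtimes B$ shows that the transposed fibrewise Verdier dual $A^\vee$ is a monoidal dual (compare [MT, §3.5]):
$$\operatorname{Hom}(A*Y,Z)=\operatorname{Hom}(Y,A^\vee*Z),\qquad \operatorname{Hom}(Y*A^\vee,Z)=\operatorname{Hom}(Y,Z*A).$$
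The functor $A\mapsto A^\vee$ is an anti-equivalence, so $D_G$ is rigid. It preserves the heart because $\omega(A^\vee)=\omega(A)^*$. It exchanges $!$- and $*$-extensions, and the orbits $\lambda$ and $-w_0\lambda$.

## 4. Rank one

**Proposition 4.1.** *Theorem A holds when $G$ is the product of $GL_2$ and a split torus.*

We omit the index $i$. Both categories decompose according to the value of $(n^+,n^-)$ on weights. Geometrically, $n^+$ records the action of the central element $-1\in GL_2(\mathbf R)$, and $n^++n^-$ is the parity of the component. Call the part $(1,1)$ *odd*.

### Step 1. Three elementary facts

**(i)** For $h=\langle\alpha,\lambda\rangle\ge1$, the nonempty intersections $S_\mu\cap\mathrm{Gr}^\lambda$ are a point, $\mathbf R^h$, and $\mathbf R^d\setminus\mathbf R^{d-1}$ for $0<d<h$ [MT, §2.2]. So $\tilde\Delta_\gamma$ is perverse, and by duality so is $\tilde\nabla_\gamma$. We have $\dim\omega\Delta_\gamma=2h(\gamma)$ when $h(\gamma)\ge1$. Since the $\Delta_\gamma$ span the Grothendieck group, all $\Lambda$-characters are symmetric under the Weyl group. An object has a $\Delta$-filtration exactly when its stalks lie in the perverse degrees. This property passes to summands.

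**(ii)** Let $V$ be a simple object on an orbit $\mathbf{RP}^1$, and let $h=h(\gamma)\ge1$. The convolution fibre for $\Delta_\gamma*V$ is a point over the orbit of dimension $h+1$. Over the orbit of dimension $h-1$ it is $\mathbf R$ if $h\ge2$. It is empty over all other orbits. Odd objects have no stalks on point orbits. So $\Delta_\gamma*V$ has a $\Delta$-filtration if $h\ge2$ or if the product is odd. If $h=1$ and the product is odd, it is a single $\Delta$.

**(iii)** On an odd module, $E^\pm$ and $F^\pm P$ generate a Clifford algebra $\mathrm{Mat}_4$ commuting with $e,f$. On $\ker E^+\cap\ker E^-$, the operators $e,f$ and $[e,f]=h/2-1$ form an $\mathfrak{sl}_2$-triple. So the odd part of $\operatorname{Rep}U_G$ is semisimple. Its simple objects are determined by their top weights $\gamma$, and have dimension $2h(\gamma)$.

### Step 2. The operators $E^\pm$

The set $S_\mu$ is closed in $S_\mu\cup S_{\mu+\alpha^\vee}$. Let $E^+:\omega_\mu\to\omega_{\mu+\alpha^\vee}$ be the connecting map. It has weight $\beta^+$. It also exists in the family over $\Sigma_2$. Over the interior it is the first differential of a tensor product of filtered complexes. So on a convolution it acts by $E^+\otimes1+(-1)^\rho\otimes E^+$, as in (1).

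Let $\mathcal D$ be the orientation local system of the vector bundle with fibre $t^{-r}\mathcal O^2/\mathcal L$ at a lattice $\mathcal L$, for $r$ large and even. It is equivariant and independent of $r$. At $t^\mu$, with $\mu=(\mu_1,\mu_2)$, orient the two coordinate summands by their monomial bases. This trivializes $\mathcal D$ on $S_\mu$. The group $\pi_0T(\mathbf R)$ acts on this trivialization by $(\mu_1,\mu_2)\bmod2$. Hence the connecting map for $A\otimes\mathcal D$ gives a natural operator $\partial$ on $\omega(A)$ of weight $\beta^-$.

Over $\Sigma_2$ use the bundle $((t-x_1)(t-x_2))^{-r}\mathbf R[t]^2/\mathcal L$, with monomial bases at the fixed points. The Chinese remainder isomorphism in each coordinate has positive determinant, since $x_1<x_2$ and $r$ is even. So at $(t^\mu,t^\nu)$ our orientation differs from the product orientation only by the reordering sign $(-1)^{\mu_2\nu_1}$. The Leibniz rule on $\omega_\mu A\otimes\omega_\nu B$ becomes
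$$\partial(z\otimes z')=(-1)^{\nu_1}\partial z\otimes z'+(-1)^{\langle\rho,\mu\rangle+\mu_2}z\otimes\partial z'.$$
Put $E^-=c\,(-1)^{\mu_1}\partial$ on $\omega_\mu$, where $c\ne0$ is chosen in Step 4. On convolutions it acts by $E^-\otimes1+(-1)^{\rho+\alpha}\otimes E^-$, as in (1).

If $h(\gamma)=1$, say that $\gamma$ has *type* $a$ when $n^a(\gamma)=1$. In type $+$, the element $-1$ of the connected group $SO(2)$ acts on $\mathrm{IC}_\gamma$ by $-1$. So $\mathrm{IC}_\gamma$ has no cohomology. In type $-$, the same holds for $\mathrm{IC}_\gamma\otimes\mathcal D$. Thus in type $a$ the weights of $\mathrm{IC}_\gamma$ are $\gamma$ and $\gamma-\beta^a$, and $E^a\neq0$.

### Step 3. A comparison category

Let $\mathcal E$ be the category of objects $A\in\mathrm{Sat}_G$ together with a module structure on $\omega(A)$ extending the geometric $E^\pm$. Morphisms are morphisms of sheaves that induce module maps. This is a finite-length abelian monoidal category, with exact faithful monoidal functors to $\mathrm{Sat}_G$ and $\operatorname{Rep}U_G$. It is rigid, because duals of graded spaces with operators $E^\pm$ are unique.

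If $h(\delta)=n^\pm(\delta)=0$, there is a unique one-dimensional object $k_\delta\in\mathcal E$ of weight $\delta$. If $\gamma$ has type $a$, there is a unique two-dimensional object $V_\gamma$ with top weight $\gamma$. Indeed, (R2) determines $F^a$, the remaining operators vanish, and the relations hold. Call the $V_\gamma$ *letters*. Call tensor products of letters and objects $k_\delta$ *words*.

By uniqueness, $k_\delta\otimes V_\gamma\cong V_{\gamma+\delta}\cong V_\gamma\otimes k_\delta$, and both duals of a letter are letters of the same type.

Letters of different types commute up to isomorphism. The two products are isomorphic as sheaves by (ii), and as modules by (iii). The two isomorphisms are proportional, since the bottom weight line generates under $E^\pm$.

So a word is determined up to isomorphism by its top weight and its number of letters of each type.

### Step 4. Decomposing odd words

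Fix $\theta$ with $h(\theta)=2$ and $n^\pm(\theta)=0$. Let $W^a$ be the product of two letters of type $a$ with top weight $\theta$. Coevaluation and evaluation give nonzero maps
$$k_\delta\to W^a\to k_\delta,\qquad \delta=\theta-\beta^a .$$
Their composite is zero, because $\ker E^a=\operatorname{im}E^a$ in the middle weight. Let $R^a$ be the homology. Its weights are $\theta$ and $\theta-(2\alpha^\vee,0)$.

As a sheaf, $R^a$ is $\mathrm{IC}_\theta$. As a module, it is the standard representation of the $\mathfrak{sl}_2$-triple $(e,h/2,f)$. It is determined by the nonzero map $e$ between the two weight lines of $\mathrm{IC}_\theta$. This map is induced by $-E^aK^a\otimes E^a$. It is independent of $c$ for $a=+$, and proportional to $c^2$ for $a=-$. Choose $c$ so that $R^+\cong R^-$, and call this object $R$.

Let $V$ be a letter of type $a$. By the zigzag identities, both displayed maps split after tensoring with $V$ on either side. Hence
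$$V\otimes W^a\cong(V\otimes k_\delta)^{\oplus2}\oplus(V\otimes R),$$
and similarly for $W^a\otimes V$. Krull–Schmidt gives $V\otimes R\cong R\otimes V$.

The object $R$ is the only two-dimensional composition factor of $W^a$. So $R$ commutes with all $k_\delta$ up to isomorphism, and its duals are twists of $R$ by such objects. There are therefore nonzero morphisms $R\otimes R\to k_{\delta'}\to R\otimes R$. By $\mathfrak{sl}_2$-theory their composite is a nonzero multiple of $1-\mathrm{flip}$. Thus the flip is a morphism in $\mathcal E$. Symmetric powers of $R$ exist in $\mathcal E$, and the Clebsch–Gordan decomposition holds there.

It follows that every odd word is a direct sum of objects
$$M_\gamma=V\otimes V'\otimes\operatorname{Sym}^mR,$$
where $V,V'$ are letters of different types and $\gamma$ is the top weight. Every odd $\gamma\in\Gamma^+$ occurs in some odd word. We have $h(\gamma)=2m+2$ and $\dim M_\gamma=2h(\gamma)$.

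By (iii), $M_\gamma$ is simple as a module.

Write an odd word as $V\otimes V'$ followed by pairs of letters of equal type. By (ii), it has a $\Delta$-filtration. By (i) and dimension, $M_\gamma\cong\Delta_\gamma$ as a sheaf. The dual of $M_\gamma$ is an indecomposable summand of an odd word, hence is another $M_{\gamma'}$. So also $M_\gamma\cong\nabla_\gamma$. Thus $M_\gamma$ is simple as a sheaf. Since $\operatorname{Ext}^1(\Delta,\nabla)=0$, the odd part of $\mathrm{Sat}_G$ is semisimple.

### Step 5. Conclusion

By Step 4, Hom spaces between odd words agree in $\mathcal E$, $\mathrm{Sat}_G$ and $\operatorname{Rep}U_G$.

Call a word *full* if it has letters of both types. A full word is an odd word tensored with a word. By rigidity it is projective in $\mathrm{Sat}_G$ and in $\operatorname{Rep}U_G$, and its Hom spaces to all words agree in the three categories.

Let $L$ be simple in $\mathrm{Sat}_G$ or $\operatorname{Rep}U_G$. Choose a word $W$ such that $L\otimes W$ is odd. Some odd word $W'$ maps nontrivially to $L\otimes W$. So the full word $W'\otimes W^\vee$ surjects onto $L$. Hence every object of either category has a presentation by sums of full words.

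The cokernels in $\mathcal E$ of maps between such sums form a monoidal subcategory. Both forgetful functors are equivalences on it. This proves Proposition 4.1. ∎

## 5. Generation and universal vectors

Return to arbitrary standard $G$. Through $\mathrm{CT}_i$ and Proposition 4.1, all the generators act naturally on $\omega(A)$ for $A\in\mathrm{Sat}_G$. They satisfy (R1)–(R3) and (1). Also, $\Lambda$-characters are invariant under the Weyl group. We do not yet know (R4).

**Proposition 5.1.** *The space $\omega\Delta_\gamma$ is generated by its top vector under $\mathcal N^-$, and by its bottom vector under $\mathcal N^+$.*

*Proof.* Let $\mathcal L$ be the local system on $\mathrm{Gr}^\lambda$ labelled by $\gamma$. Fix $\mu$, and put $Z=S_\mu\cap\mathrm{Gr}^\lambda$ and $d=\langle\rho,\mu-w_0\lambda\rangle$. Then $\omega_\mu\Delta_\gamma=H^d_c(Z,\mathcal L)$, and $\dim Z\le d$.

Let $O_i=G_i(\mathcal O)t^\mu$. Let $Z_i\subset Z$ be the preimage of $O_i$ under the retraction $S_\mu\to\mathrm{Gr}_{G_i}$. It is Zariski closed, since the image of $S_\mu$ meets no smaller orbit. Let $J_i\subset H_c^d(Z,\mathcal L)$ be the image of $H_c^d(Z\setminus Z_i,\mathcal L)$. Top-degree compactly supported cohomology is right exact, so
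$$\omega_\mu\Delta_\gamma\Big/\sum_iJ_i\;\cong\;H^d_c\Big(\bigcap_iZ_i,\mathcal L\Big).\tag{2}$$

Consider $\mathrm{CT}_i\Delta_\gamma$ on the component containing $O_i$. The open–closed triangle for $\overline{O_i}$ shows that $J_i$ is the $\mu$-weight space of the smallest subobject whose quotient is supported on $\overline{O_i}$. By Proposition 4.1 and symmetry of weights, this subobject is generated by the weight spaces with $h_i>|\langle\alpha_i,\mu\rangle|$. It is also generated by those with $h_i<-|\langle\alpha_i,\mu\rangle|$. Hence $J_i$ lies in the sum of the images of the lowering generators, and also in that of the raising generators.

Now make the same argument on complex points. Under the complex Satake equivalence, $\mathrm{CT}_i$ is restriction to the dual Levi subgroup [BG], [BR]. So $H_c^{2d}(\bigcap Z_i(\mathbf C))$ is the corresponding quotient of the $\mu$-weight space of the irreducible $G^\vee$-module of highest weight $\lambda$. If $\mu$ is dominant, the complex $J_i$ contains the image of the $i$-th Chevalley lowering operator. If $\mu$ is antidominant, it contains the image of the raising operator. The quotient therefore vanishes for dominant $\mu\ne\lambda$ and for antidominant $\mu\ne w_0\lambda$. In these cases $\dim\bigcap Z_i<d$, so (2) vanishes.

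If $\langle\alpha_i,\mu\rangle<0$ for some $i$, rank-one symmetry already shows that $\omega_\mu$ is spanned by images of lowering generators. So this holds for every $\mu\neq\lambda$. The symmetric statement holds for raising generators and $\mu\ne w_0\lambda$. Induction on weights finishes the proof. ∎

Write $v$ for a top vector of $\omega\Delta_\gamma$. The object $\nabla_{\gamma'}^\vee$ is again some $\Delta$. Write $\xi$ for its bottom vector. As a functional, $\xi$ is projection to the top line of $\omega\nabla_{\gamma'}$. For homogeneous $x\in\mathcal N^+$ and $y\in\mathcal N^-$, formula (1) gives
$$x(v\otimes\xi)=\pm\, v\otimes x\xi,\qquad y(v\otimes\xi)=\pm\, yv\otimes\xi.\tag{3}$$

**Proposition 5.2.** *Let $A\in\mathrm{Sat}_G$, and let $z\in\omega(A)$ have weight $\eta\in\Gamma$. If $\gamma-\gamma'=\eta$ and all $h_i(\gamma')$ are sufficiently large, there is a morphism $\Delta_\gamma*\nabla_{\gamma'}^\vee\to A$ taking $v\otimes\xi$ to $z$.*

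*Proof.* Write $A=B^\vee$. By duality it suffices to prove that
$$\operatorname{Hom}(B*\Delta_\gamma,\nabla_{\gamma'})\to\omega_{\gamma'-\gamma}(B)^*,\qquad\varphi\mapsto\xi\varphi(\,\cdot\otimes v)\tag{4}$$
is bijective.

By Proposition 5.1 and (1), $\omega B\otimes\omega\Delta_\gamma$ is generated by $\omega B\otimes v$ under $\mathcal N^-$. The functional $\xi\varphi$ kills the images of lowering generators. If it also kills $\omega B\otimes v$, it is zero. The image of $\varphi$ then misses the socle $\mathrm{IC}_{\gamma'}$, so $\varphi=0$. Thus (4) is injective.

Write $\gamma=(\lambda,\chi)$ and $\gamma'=(\lambda',\chi')$. It now suffices to compare dimensions after summing over $\chi'$. Put $\kappa=w_0\lambda'$ and $\zeta=w_0(\lambda'-\lambda)$. By adjunction, the sum on the left is the dimension of the stalk of $B*\tilde\Delta_\gamma$ at $t^\kappa$ in degree $\langle\rho,\kappa\rangle$. This stalk is
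$$H_c^{\langle\rho,\zeta\rangle}\big(t^\kappa\mathrm{Gr}^{\zeta-\kappa},B\otimes\mathcal L'\big)$$
for a rank-one local system $\mathcal L'$.

Only finitely many $S_\nu$ meet $\operatorname{supp}B$. The groups $t^\kappa N(\mathcal O)t^{-\kappa}$ exhaust $N(\mathcal K)$ as $\kappa$ becomes very antidominant. So for each of these $\nu$ we may assume that $\nu-\kappa$ is dominant and
$$S_\nu\cap\operatorname{supp}B\subset t^\kappa N(\mathcal O)t^{\nu-\kappa}\subset t^\kappa\mathrm{Gr}^{\nu-\kappa}.$$
The sets on the right are disjoint. Hence $t^\kappa\mathrm{Gr}^{\zeta-\kappa}$ and $S_\zeta$ have the same intersection with $\operatorname{supp}B$. The local system $\mathcal L'$ is trivial there, because $t^\kappa N(\mathcal O)t^{\zeta-\kappa}$ is contractible. The stalk therefore has dimension $\dim\omega_\zeta B=\dim\omega_{\lambda'-\lambda}B$, as required. ∎

## 6. Proof of Theorem A for standard groups

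**The relations (R4).** Induct on total height. For different indices, the weight of $[x,y]$ lies outside $Q^+\cup-Q^+$. So $[x,y]$ kills $v$ and $\xi$. By Lemma 2.1(a) it kills $v\otimes\xi$. By Proposition 5.2 it vanishes on every object. Thus $\omega$ lifts to an exact faithful monoidal functor $\mathrm{Sat}_G\to\operatorname{Rep}U_G$.

**Fullness.** The vector $v\otimes\xi$ generates $\omega(\Delta_\gamma*\nabla_{\gamma'}^\vee)$. Indeed, by (3) and Proposition 5.1, raising operators produce $v\otimes\omega\nabla^\vee_{\gamma'}$, and lowering operators then produce everything. By Proposition 5.2, the submodule of $\omega A$ generated by any weight vector comes from a subobject of $A$. Hence every submodule does. Applying this to the graph of a module map proves fullness. It also shows that the essential image is closed under subquotients.

**Essential surjectivity.** A *test pair* consists of finite-dimensional modules $M=\mathcal N^-v$ and $M'=\mathcal N^+\xi$. Here $v,\xi$ are nonzero weight vectors, killed by the raising and lowering generators respectively. Formula (3) holds for every test pair.

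**Lemma 6.1.** *Let $\mathcal A$ be a class of objects of $\operatorname{Rep}U_G$, and let $\mathcal I^\pm\subset\mathcal N^\pm$ be its annihilators. Suppose that for every $\eta\in\Gamma$ and $m\ge1$ there is a test pair such that:*

- *$M\otimes M'\in\mathcal A$, and $v\otimes\xi$ has weight $\eta$;*
- *in heights at most $m$, $\operatorname{Ann}_{\mathcal N^-}(v)\subset\mathcal I^-$ and $\operatorname{Ann}_{\mathcal N^+}(\xi)\subset\mathcal I^+$.*

*Then every $V\in\operatorname{Rep}U_G$ is a quotient of a finite sum of objects of $\mathcal A$.*

*Proof.* We first show that $\mathcal I^-$ kills $V$, by induction on height. Let $y\in\mathcal I^-$ be homogeneous of positive height. Let $x$ be a raising generator with index $i$, and fix $\eta$. Relations (R2)–(R4) give an identity
$$[x,y]=y_0+y_+E_i^++y_-E_i^-,$$
valid on the $\eta$-weight space of every module. Here $y_0,y_\pm\in\mathcal N^-$ are homogeneous and of smaller height than $y$.

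Apply the identity to $v\otimes\xi$ in a test pair as in the hypothesis, with $m$ large. The left side is zero. We have $E_i^a\xi\ne0$. Otherwise $E_i^a\in\mathcal I^+$, and (R2) would force $n_i^a=0$ on all weights in $\mathcal A$, whereas every weight occurs.

The component whose second factor has weight $\operatorname{wt}\xi+\beta_i^a$ is $\pm y_av\otimes E_i^a\xi$. This uses $\beta_i^+\ne\beta_i^-$, which holds for standard $G$. Thus $y_\pm\in\mathcal I^-$, and then $y_0\in\mathcal I^-$ by (3). By induction, $y$ commutes on $V$ with all raising generators.

Let $\mathbf C_y$ be a line of weight $\operatorname{wt}y$ on which raising generators act by zero. Then $y:V\otimes\mathbf C_y\to V$ commutes with raising generators. By duality it gives a vector of weight $\operatorname{wt}y$ in $V^\vee\otimes V$ killed by them. If this vector were nonzero, rank-one symmetry would make its weight dominant. But no nonzero element of $-Q^+$ is dominant. So $y$ kills $V$. The same argument, with raising and lowering and the two tensor factors exchanged, shows that $\mathcal I^+$ kills $V$.

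Now let $z\in V$ have weight $\eta$. Choose $m$ so that all monomials in $\mathcal N^\pm$ of height greater than $m$ kill $V$, and take a corresponding test pair. Then $\operatorname{Ann}(v)$ and $\operatorname{Ann}(\xi)$ kill $V$.

Let $\tilde M=\mathcal N^-\tilde v$ be the universal, possibly infinite-dimensional, module generated by a vector of weight $\operatorname{wt}v$ killed by raising generators. By (3), there is an $\mathcal N^+$-map $\mathbf C\tilde v\otimes M'\to V$ with $\tilde v\otimes\xi\mapsto z$. Dualizing $M'$ and using the universal property extends it to a module map $\tilde M\otimes M'\to V$.

Let $J=\ker(\tilde M\to M)$. The submodule $J\otimes M'$ is generated under $\mathcal N^+$ by
$$J\otimes\xi=\operatorname{Ann}(v)\cdot(\tilde v\otimes\xi),$$
which maps to zero. So the map factors through $M\otimes M'$, and its image contains $z$. ∎

Take $\mathcal A=\omega(\mathrm{Sat}_G)$. Let $\mathcal J_\gamma\subset\mathcal N^-$ be the annihilator of the top vector of $\Delta_\gamma$. Adjunction gives a map $\Delta_{\gamma+\gamma'}\to\Delta_\gamma*\Delta_{\gamma'}$ that is an isomorphism on the open orbit, hence on the top and bottom lines. Projecting to the top line of the second factor gives $\mathcal J_{\gamma+\gamma'}\subset\mathcal J_\gamma$.

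In heights at most $m$ these spaces are finite-dimensional. So they equal $\bigcap_\gamma\mathcal J_\gamma$ in those heights once all $h_i(\gamma)$ are large. This intersection lies in $\mathcal I^-$ by (3) and Proposition 5.2. The same argument works for bottom vectors.

Thus the pairs $(\omega\Delta_{\eta+\gamma'},\omega\nabla^\vee_{\gamma'})$, for sufficiently dominant $\gamma'$, satisfy Lemma 6.1. The essential image is closed under sums and quotients, so it is all of $\operatorname{Rep}U_G$. ∎

## 7. Proof of Theorem B for standard groups

In higher rank $\tilde\Delta_\gamma$ need not be perverse. We use the following weaker fact.

**Lemma 7.1.** *Let $\gamma=(\lambda,\chi)$. The supports of $\tau^{<0}\tilde\Delta_\gamma$ and $\tau^{>0}\tilde\nabla_\gamma$ contain no orbit $\lambda-k\alpha_i^\vee$ with $k\ge0$.*

*Proof.* By duality it suffices to treat $\tilde\Delta_\gamma$. Put $\alpha_j=-w_0\alpha_i$. Consider the union of the $S_\nu\cap\overline{\mathrm{Gr}^\lambda}$ for $\nu\in w_0\lambda+\mathbf Z\alpha_j^\vee$. It is closed. It is also the attractor of one component of $\mathrm{Gr}_{G_j}$ under a generic dominant central cocharacter of $G_j$.

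Both limits of any point in this union thus lie in that component. An ample line bundle has constant weight on the component, so the point is fixed. The union therefore meets $\mathrm{Gr}^\lambda$ exactly in $G_j(\mathcal O)t^{w_0\lambda}$.

By fact (i) of Section 4, $\omega_\nu\tilde\Delta_\gamma$ lies in degree zero for these $\nu$. So $\omega_\nu\tau^{<0}\tilde\Delta_\gamma=0$. If some orbit $\lambda-k\alpha_i^\vee$ were in the support, take $k$ minimal. That orbit would be open in the support, and would contribute the weight $w_0\lambda+k\alpha_j^\vee$. This is a contradiction. ∎

Call a morphism from $A\in\mathrm{Sat}_G$ *effaceable* if its composite with some epimorphism $A'\to A$ in $\mathrm{Sat}_G$ is zero. The realization functor is an equivalence if all morphisms $A\to B[n]$, with $A,B$ perverse and $n>0$, are effaceable [BBD, 3.1.16], [Ach, §A.7].

This holds for $n=1$. Let $n\ge2$, and assume it holds in smaller positive degrees. Removing one cohomology object at a time gives:

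$(*)$ *Every morphism from a perverse sheaf to a complex with perverse cohomology in degrees $[1-n,-1]$ is effaceable.*

The adjunction between $A\to B[n]$ and $A*B^\vee\to\mathbf 1[n]$ preserves effaceability. In one direction, convolve the epimorphism with $B^\vee$. In the other, convolve it with $B$ and pull back along $A\to A*B^\vee*B$. So it suffices to treat a morphism $c:A\to\mathbf 1[n]$.

Let $A_0\subset A$ be the sum of the images of all morphisms in $\mathrm{Sat}_G$ that kill $c$. By finite length it is itself such an image. Suppose $A/A_0\ne0$.

Then $A/A_0$ has a weight $\zeta\in\Lambda$ that either lies outside $Q^+\cup-Q^+$, or is zero or a multiple of a simple coroot. To see this, use Weyl invariance of its weights. A vector not proportional to a coroot is orthogonal to a regular element. After that element is made dominant, the vector lies outside $Q^+\cup-Q^+$.

By Proposition 5.2 there is a morphism
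$$\varphi:\Delta_\gamma*\nabla_{\gamma'}^\vee\to A$$
whose image is not in $A_0$. Here the $\Lambda$-parts $\lambda,\lambda'$ of $\gamma,\gamma'$ are regular, and $\lambda-\lambda'=\zeta$. The composite $c\varphi$ corresponds to a morphism $c':\Delta_\gamma\to\nabla_{\gamma'}[n]$. We show that $c'$ is effaceable.

Consider the truncation triangles
$$C\to\tilde\Delta_\gamma\to\Delta_\gamma,\qquad\nabla_{\gamma'}\to\tilde\nabla_{\gamma'}\to C',$$
with $C\in D^{\le-1}$ and $C'\in D^{\ge1}$. By Lemma 7.1 and the choice of $\zeta$, the support of $C$ misses $\mathrm{Gr}^{\lambda'}$, and the support of $C'$ misses $\mathrm{Gr}^\lambda$. Hence
$$\operatorname{Hom}^\bullet(C,\tilde\nabla_{\gamma'})=0=\operatorname{Hom}^\bullet(\tilde\Delta_\gamma,C').$$
Moreover $\operatorname{Hom}(\tilde\Delta_\gamma,\tilde\nabla_{\gamma'}[n])=0$. For $\lambda\ne\lambda'$ this is adjunction. For $\lambda=\lambda'$ it holds because the stabilizer of a regular point is homotopy equivalent to the finite group $\pi_0T(\mathbf R)$.

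Thus $\operatorname{Hom}(\Delta_\gamma,\tilde\nabla_{\gamma'}[n])=0$, so $c'$ factors through $C'[n-1]$. The resulting map $\Delta_\gamma\to C'[n-1]$ factors through $C[1]$. Since $C'[n-1]\in D^{\ge2-n}$, it factors through $\tau^{\ge2-n}(C[1])$. This complex lies in degrees $[2-n,-2]$, so $c'$ is effaceable by $(*)$.

It follows that $\operatorname{im}\varphi\subset A_0$, a contradiction. Hence $A_0=A$. ∎

## 8. Proof of Theorem C

We identify $\mathrm{Sat}_G$ with $\operatorname{Rep}U_G$, and write $\mathsf E,\mathsf F$ for Lusztig's generators. We use three known facts, valid at $q=\sqrt{-1}$ in simply laced type [Lus, Ch. 35], [Neg, Theorems 8.7 and 10.12]. They pass from simply connected groups to $G^\vee$ by decomposing weights into cosets of the root lattice.

- **(Q1)** If $\nu_0$ is restricted and $\nu_1$ is dominant with all $\langle\alpha_i,\nu_1\rangle$ even, then $L(\nu_0+\nu_1)\cong L(\nu_0)\otimes L(\nu_1)$. The $\mathsf E_i,\mathsf F_i$ kill $L(\nu_1)$.
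- **(Q2)** A restricted simple module remains simple over the small quantum group. Thus its top line generates it under the $\mathsf F_i$, and is the joint kernel of the $\mathsf E_i$.
- **(Q3)** $\mathrm{St}$ is projective and injective.

### Construction of Res

Choose $\varepsilon:I\to\{\pm\}$ taking different values on adjacent vertices. Choose a bilinear form $\mathsf B:\Lambda\times\Lambda\to\mathbf Z/2$ with
$$\big(\mathsf B(\alpha_i^\vee,\cdot),\,\mathsf B(\cdot,\alpha_i^\vee)\big)=\begin{cases}(0,\alpha_i)&\varepsilon(i)=+,\\(\alpha_i,0)&\varepsilon(i)=-.\end{cases}$$
It exists because these conditions agree on pairs of simple coroots, which are part of a basis of $\Lambda$. Define
$$\tau:\Lambda\oplus\Lambda\to\Gamma,\qquad\tau(\nu,\nu')=\big(\nu+\nu',\ \mathsf B(\nu,\cdot)+\mathsf B(\cdot,\nu')\big).$$

Label the simple roots $\tilde\alpha_s$ and coroots $h_s$ of $G^\vee\times G^\vee$ by $s=(i,a)$, with $(i,\varepsilon(i))$ in the first factor. Then
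$$\tau(\tilde\alpha_{(i,a)})=\beta_i^a,\qquad n_i^a\circ\tau\equiv h_{(i,a)},\qquad h_i\circ\tau=h_{(i,+)}+h_{(i,-)}.$$
Write $K_s=K_i^a\circ\tau$ and $P_s=P_i\circ\tau$.

Choose a $\mathbf C^\times$-valued bicharacter $\sigma$ on $\Lambda\oplus\Lambda$ such that
$$\sigma(\cdot,\tilde\alpha_s)/\sigma(\tilde\alpha_s,\cdot)=K_sq^{-h_s},\qquad\sigma(\tilde\alpha_s,\tilde\alpha_s)=1.$$
This is possible because the $\tilde\alpha_s$ are part of a basis, $K_s(\tilde\alpha_s)=q^2$, and $K_s(\tilde\alpha_t)K_t(\tilde\alpha_s)=(-1)^{h_s(\tilde\alpha_t)}$. Put $u_s=\sigma(\tilde\alpha_s,\cdot)^{-1}$ and $u_s'=\sigma(\cdot,\tilde\alpha_s)$, so that $u_su_s'=P_sq^{h_s}$.

Given a module for $G^\vee\times G^\vee$, grade it by $\Gamma$ using $\tau$. For $s=(i,a)$ put
$$E_i^a=\mathsf E_su_s,\quad F_i^a=q^{-1}\mathsf F_su_s',\quad e_i=q\sum_a\mathsf E_s^{(2)}u_s^2,\quad f_i=q^{-1}\sum_a\mathsf F_s^{(2)}u_s'^2.\tag{5}$$

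For one index $s$, with $h=h_s$ and $n=h\bmod2$, Lusztig's commutation formulas [Lus, §23.1] specialize to
$$[\mathsf E,\mathsf F]=nq^{h-1},\qquad[\mathsf E^{(2)},\mathsf F]=(1-n)\mathsf Eq^h,\qquad[\mathsf F^{(2)},\mathsf E]=(1-n)\mathsf Fq^h,$$
$$[\mathsf E^{(2)},\mathsf F^{(2)}]=(-1)^h\big(\tfrac12(h+n)-n\,\mathsf E\mathsf Fq^{h-1}\big).$$
For $s\ne t$, raising and lowering terms in (5) commute, since $u_s(\tilde\alpha_t)u_t'(\tilde\alpha_s)=1$. Together these give (R2)–(R4). For $s=(i,+)$ and $t=(i,-)$, we have $\sigma(\tilde\alpha_t,\tilde\alpha_s)=-\sigma(\tilde\alpha_s,\tilde\alpha_t)$. With $\mathsf E^2=\mathsf F^2=0$, this gives (R1). So (5) defines $\operatorname{Res}$.

Lusztig's coproduct is
$$\mathsf E\mapsto\mathsf E\otimes1+q^h\otimes\mathsf E,\qquad\mathsf F\mapsto\mathsf F\otimes q^{-h}+1\otimes\mathsf F.$$
The middle terms for $\mathsf E^{(2)}$ and $\mathsf F^{(2)}$ are $q\,\mathsf Eq^h\otimes\mathsf E$ and $q\,\mathsf F\otimes\mathsf Fq^{-h}$. Conjugating by the operator $\sigma(\operatorname{wt},\operatorname{wt})$ turns the action of (5) on a tensor product into (1). Hence $\operatorname{Res}$ is monoidal.

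### Part 1

Given $\gamma=(\lambda,\chi)$, choose a restricted $\nu'$ with $\langle\alpha_i,\nu'\rangle=n_i^{-\varepsilon(i)}(\gamma)$, and put $\nu=\lambda-\nu'$. Then
$$\gamma=\tau(\nu,\nu')+\delta,\tag{6}$$
where $\delta=(0,\chi_0)$ and all $n_i^\pm(\delta)=0$. Such a $\chi_0$ is a character of $\pi_0G(\mathbf R)$, and twisting by it just shifts the grading. If $\gamma\in\Gamma^+$, then $\nu$ is dominant.

Apply Lemma 6.1 to the submodules of twists of objects $\operatorname{Res}V$. For test pairs, take the submodules generated by the top and bottom vectors of two Weyl modules with large highest weights. By (6), every weight $\eta$ occurs.

An element $y\in\mathcal N^-$ acts through $\sum_\beta y_\beta\,\sigma(\cdot,\beta)$, where $y_\beta$ is an element of weight $-\beta$ in Lusztig's negative part, independent of $V$. If $y$ has bounded height and kills the top vector of a sufficiently large Weyl module, every $y_\beta$ is zero. The same holds for $\mathcal N^+$. So the lemma applies and proves part 1.

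### Part 2

Put $L(\nu,\nu')=\operatorname{Res}(L(\nu)\boxtimes L(\nu'))$. Suppose $\nu'$ is restricted, and let $v'$ be the top vector of $L(\nu')$.

By (Q2), the joint kernel of the $E$'s of the second factor is $L(\nu)\otimes v'$. On this space, the other raising generators act as rescalings of the $\mathsf E_i,\mathsf E_i^{(2)}$ of the first factor. These generate Lusztig's positive part, so their joint kernel is the top line. In the same way, the quotient by the images of all lowering generators is the top line. Hence $L(\nu,\nu')$ is simple. By (6), its twists give every $\mathrm{IC}_\gamma$.

### Part 3

For arbitrary dominant $\nu,\nu'$, (Q1) gives
$$L(\nu,\nu')\cong L(\nu_0,\nu_0')\otimes L(\nu_1,\nu_1').$$
On the second factor all $E,F,n$ vanish, and $e_i,f_i,h_i/2$ satisfy the Chevalley relations. That factor is therefore semisimple. By (6), its simple summands are twists of modules $L(\mu,0)$ with all $\langle\alpha_i,\mu\rangle$ even. So $L(\nu,\nu')$ is a sum of twists of the simple modules $L(\nu_0+\mu,\nu_0')$. Their top weights have the same values of $n_i^\pm$ as $\tau(\nu,\nu')$.

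Call a simple object *Steinberg* if all $n_i^\pm$ equal 1 on its top weight. By (Q1) and (Q3), $L(\nu)\boxtimes L(\nu')$ is projective and injective when all $h_s(\nu,\nu')$ are odd. Hence every $\operatorname{Res}V$ is the direct sum of Steinberg simple objects and an object with no Steinberg composition factor. This property passes to twists, sums and subquotients. By part 1 it holds for all objects.

In particular, $S=L(\rho^\vee,\rho^\vee)$ is projective and injective. Every $A$ is a quotient of the projective object $A\otimes S\otimes S^\vee$.

Put $\Psi(V)=\operatorname{Res}(V\boxtimes\mathrm{St})$. By part 2, $\Psi$ takes distinct simple objects to distinct simple objects. We have
$$\Psi(Y\otimes\mathrm{St})=\operatorname{Res}(Y\boxtimes\mathbf 1)\otimes S.$$
Every projective or injective object of $\operatorname{Rep}_q(G^\vee)$ is a summand of some $Y\otimes\mathrm{St}$. So $\Psi$ preserves projectives and injectives. Moreover,
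$$\dim\operatorname{Hom}(\Psi(Y\otimes\mathrm{St}),\Psi V)=[\Psi(Y^\vee\otimes V):S]=[Y^\vee\otimes V:\mathrm{St}]=\dim\operatorname{Hom}(Y\otimes\mathrm{St},V).$$
Using projective presentations, the exact faithful functor $\Psi$ is therefore fully faithful. It takes projective covers and injective hulls of simple objects to projective covers and injective hulls. Its image is thus a sum of blocks. ∎

## 9. Arbitrary split groups

We deduce the remaining cases of Theorems A and B in two steps.

**Simply connected derived group.** The group $G'=(G\times T)/Z(G)$ is standard. It contains $G$, and the quotient is a split torus $S$. Then $\mathrm{Gr}_G$ is a union of components of $\mathrm{Gr}_{G'}$. Restrict to these components.

Let $H\subset G'(\mathcal O)$ be the preimage of the contractible identity component of $S(\mathcal O)$. Forgetting from $H$ to $G(\mathcal O)$ is fully faithful on equivariant derived categories. It is essentially surjective, since both groups have the same orbits and the same equivariant local systems on them.

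The quotient $\pi=G'(\mathcal O)/H$ is finite. So $\mathrm{Sat}_G$ is the category of modules over the function algebra $\mathbf C^\pi$ in our part of $\mathrm{Sat}_{G'}$. This algebra is the group algebra of $\ker(X'/2X'\to X/2X)$. The functions $h_i,n_i^\pm,P_i$ are invariant under translation by that kernel. Hence $U_{G'}$-modules with $\Lambda'$-weights in $\Lambda$ and a compatible $\mathbf C^\pi$-action are the same as $U_G$-modules. This proves Theorem A for $G$.

The forgetful and induction functors are t-exact and adjoint on both sides. Given $A\to B[n]$ in $D_G$, with $A,B$ perverse and $n>0$, consider the composite
$$\operatorname{For}\operatorname{Ind}A\twoheadrightarrow A\to B[n].$$
Its adjoint $\operatorname{Ind}A\to\operatorname{Ind}B[n]$ is effaceable by Section 7. So the original morphism is effaceable, which proves Theorem B for $G$.

**The general case.** Choose a central extension $G''\to G$ by a split torus $Z$, such that $G''$ has simply connected derived group. Each component of $\mathrm{Gr}_G$ is the isomorphic image of a component of $\mathrm{Gr}_{G''}$. On it, $D_G$ is the direct summand of $D_{G''}$ on which $\pi_0Z(\mathbf R)$ acts trivially.

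The heart of this summand consists of the modules whose weights lie in the product of one coset of the coroot lattice with $X/2X\subset X''/2X''$. These are exactly the $U_G$-modules with weights over the corresponding coset in $\Lambda$. Summing over components proves Theorems A and B for every split $G$. ∎
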